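\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[The Neumann problem for general nonlocal operators]{The Neumann problem for general nonlocal operators:\\ optimal regularity and grazing jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal boundary regularity for the nonlocal Neumann problem in the class of all symmetric stable operators of order $2s$, with arbitrary spectral measure. For bounded right-hand sides and $C^{1,1}$ domains, solutions are $C^{2s-\eps}$ up to the boundary if $s\le 1/2$. If $s>1/2$, they are $C^{s+\frac12}$ and satisfy an explicit oblique derivative condition. The exponent $s+\frac12$ cannot be improved, even in a ball, because of jumps that graze the boundary.

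We also treat all symmetric L\'evy operators of order $2s$, with no homogeneity or density assumption. In $C^1$ domains solutions are $C^{s-\eps}$, and they are $C^{s+\alpha}$ if the L\'evy measure dominates that of the fractional Laplacian. In this class $C^1$ regularity fails.
\end{abstract}

\maketitle

\section{Introduction}

The boundary regularity theory for nonlocal Dirichlet problems began with the fractional Laplacian \cite{RS14,Gr}. It was extended to all stable operators \cite{RS16}, then to non-homogeneous kernels \cite{RW}, and recently to all symmetric L\'evy operators of order $2s$ \cite{GR}. These are the operators
\[
Lu(x)=\mathrm{p.v.}\int_{\R^n}\big(u(x)-u(x+z)\big)K(dz),
\]
where $s\in(0,1)$ and $K$ is an even measure on $\R^n\setminus\{0\}$ such that, for all $r>0$ and $e\in\mathbb S^{n-1}$,
\begin{equation}\label{class}
K(\{|z|>r\})\le\Lambda r^{-2s},\qquad \int_{|z|<r}|e\cdot z|^2K(dz)\ge\lambda r^{2-2s}.
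\end{equation}
The operator is \emph{stable} if, in polar coordinates $z=\rho\omega$, we have $K(dz)=\rho^{-1-2s}d\rho\,\mu(d\omega)$. The spectral measure $\mu$ may be singular, as it is for $\sum_i(-\partial_i^2)^s$.

This paper concerns the Neumann problem
\begin{equation}\label{NP}
\begin{cases}Lu=f&\text{in }\Omega,\\ \cN_\Omega u=0&\text{in }\Omega^c,\end{cases}
\qquad \cN_\Omega u(x):=\int_{x+z\in\Omega}\big(u(x)-u(x+z)\big)K(dz),
\end{equation}
which goes back to \cite{DGLZ,DRV}. Its variational theory is available for general kernels \cite{FK}, but its regularity theory has been centered on the fractional Laplacian. For that operator, H\"older continuity up to the boundary was proved in \cite{AFR} and heat kernel bounds in \cite{CKSV}. The optimal regularity was found by Dipierro, Ros-Oton, Valdinoci and Weidner \cite{DRVW}. They showed that it is given by an exponent $B_0(s)>\min\{2s,s+\frac12\}$, the real part of a zero of a Mellin symbol, and that $\partial_\nu u=0$ on $\partial\Omega$ when $s\ge\frac12$.

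Their proof uses the rotation invariance, the pointwise bounds and the homogeneity of the kernel. This leaves three questions.
\begin{itemize}
\item[(i)] \emph{What is the optimal regularity for general stable operators?}
\item[(ii)] \emph{Which local boundary condition replaces $\partial_\nu u=0$?}
\item[(iii)] \emph{What remains true for operators that are not homogeneous?}
\end{itemize}
We answer (i) and (ii) for bounded right-hand sides, and give positive and negative results on (iii).

\subsection{Main results}

Throughout, $\Omega\subset\R^n$ is open and bounded, $\nu$ is its inner unit normal, and $f\in L^\infty(\Omega)$. Solutions of \eqref{NP} are weak solutions (Definition \ref{def}), and we write
\[
M_{u,f}:=\|u\|_{L^\infty(\Omega)}+\|f\|_{L^\infty(\Omega)}.
\]
In all the theorems below, the finiteness of $M_{u,f}$ is part of the conclusion. For a stable operator with $s>\frac12$ we define the \emph{conormal vector}
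\[
\g(\nu):=\int_{\mathbb S^{n-1}}(\omega\cdot\nu)_+^{2s-1}\,\omega\,\mu(d\omega).
\]
It is a multiple of the gradient of the Fourier symbol of $L$ at $\nu$, and \eqref{class} gives $\g(\nu)\cdot\nu\ge c>0$.

\begin{theorem}\label{thm1}
Let $L$ be any stable operator satisfying \eqref{class}, and let $u$ solve \eqref{NP}.
\begin{itemize}
\item[(a)] If $s\le\frac12$ and $\partial\Omega\in C^1$, then $\|u\|_{C^{2s-\eps}(\overline\Omega)}\le CM_{u,f}$ for every $\eps\in(0,2s)$.
\item[(b)] If $s>\frac12$ and $\partial\Omega\in C^{1,1}$, then
\[
\|u\|_{C^{s+\frac12}(\overline\Omega)}\le CM_{u,f}\qquad\text{and}\qquad \g(\nu)\cdot\nabla u=0\ \text{ on }\partial\Omega .
\]
\end{itemize}
The constant $C$ depends only on $n,s,\lambda,\Lambda,\Omega$, and in \textup{(a)} on $\eps$.
\end{theorem}

For bounded $f$, the exponent $2s$ in (a) cannot be exceeded even in the interior. In (b), the exponent is strictly smaller than both the interior exponent $2s$ and the exponent $B_0$ of the problem in a half-space. It is nevertheless optimal.

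\begin{theorem}\label{thm2}
Let $n\ge2$, $s>\frac12$, $\Omega=B_1$ and $\beta>s+\frac12$.
\begin{itemize}
\item[(a)] Let $L$ be stable, $\mu(\{e\})>0$, and let $p\in\partial B_1$ satisfy $p\cdot e=0$ and $\mu(p^\perp\setminus\{\pm e\})=0$. If a solution $u$ of \eqref{NP} has $\partial_eu(p)\neq0$, then $u\notin C^\beta(\overline{B_1})$.
\item[(b)] There is a stable operator for which every solution in $C^\beta(\overline{B_1})$ is constant on $\partial B_1$. For this operator, \eqref{NP} has a solution with $f\in C^\infty(\overline{B_1})$ that is not in $C^\beta(\overline{B_1})$.
\end{itemize}
\end{theorem}

Part (a) applies in particular to $\sum_i(-\partial_i^2)^s$. The loss of regularity decreases when $\mu$ does not concentrate near hyperplanes.

\begin{theorem}\label{thm3}
In the setting of Theorem \textup{\ref{thm1}(b)}, assume that for some $\kappa\ge0$
\begin{equation}\label{kappa}
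\mu(\{|\omega\cdot e|\le t\})\le\Lambda' t^\kappa\qquad\text{for all }e\in\mathbb S^{n-1},\ t\in(0,1].
\end{equation}
If $\beta:=s+\frac{1+\kappa}2<\min\{2s,B_0\}$, then $\|u\|_{C^\beta(\overline\Omega)}\le CM_{u,f}$, where $C$ also depends on $\kappa$ and $\Lambda'$.
\end{theorem}

Condition \eqref{kappa} always holds with $\kappa=0$. If $\mu$ has a bounded density, we obtain every $\beta<\min\{2s,B_0\}$, which is the range found in \cite{DRVW} for the fractional Laplacian with bounded data.

\subsection{Non-homogeneous operators}

Our last result covers the whole class \eqref{class}.

\begin{theorem}\label{thm4}
Let $K$ be any even measure satisfying \eqref{class}, let $\partial\Omega\in C^1$, and let $u$ solve \eqref{NP}.
\begin{itemize}
\item[(a)] For every $\eps\in(0,s)$ we have $\|u\|_{C^{s-\eps}(\overline\Omega)}\le CM_{u,f}$.
\item[(b)] If moreover $K(dz)\ge\lambda|z|^{-n-2s}dz$, then $\|u\|_{C^{s+\alpha}(\overline\Omega)}\le CM_{u,f}$ for some $\alpha>0$ depending only on $n,s,\lambda,\Lambda$.
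\item[(c)] If $n\ge2$ and $s>\frac12$, there are a kernel comparable to $|z|^{-n-2s}$ and $f\in C^\infty(\overline{B_1})$ such that \eqref{NP} in $B_1$ has a solution which is not in $C^1(\overline{B_1})$.
\end{itemize}
The constants in \textup{(a)} and \textup{(b)} have the same dependence as in Theorem \textup{\ref{thm1}}.
\end{theorem}

By (b), for all kernels comparable to that of the fractional Laplacian, the Neumann problem is strictly more regular than the Dirichlet problem. By (c), homogeneity cannot be dropped from Theorem \ref{thm1}(b). We do not determine the optimal exponent in the class \eqref{class}. We also do not consider estimates of order above $2s$, which \cite{DRVW} obtains for the fractional Laplacian with H\"older data.

\subsection{Grazing jumps and Liouville theorems}

The exponent $s+\frac12$ has a geometric origin. Suppose that $\mu$ has an atom at $e$, and that $e$ makes a small angle $t$ with $\partial B_1$ at some point. A jump in the direction $e$ from an exterior point at depth $d$ can reach the ball only if $d\lesssim t^2$. These jumps therefore contribute $t^{2s-1}$ to the conormal vector at scales below $t^2$, and nothing at larger scales. Hence $\nabla u$ changes by $t^{2s-1}$ over a distance $t^2$. For the Dirichlet problem, an effect of tangent directions on higher interior regularity was found in \cite{RV}.

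As in \cite{Se,RS16,AFR,DRVW}, the positive results combine a compactness argument with a Liouville theorem. Both steps need new arguments here.
\begin{itemize}
\item For singular $K$, the Harnack inequality can fail and solutions can be discontinuous outside $\Omega$. We pass to the limit weakly and then show that weak convergence improves to uniform convergence. This uses relaxed limits as in \cite{BP} and the positive nonlocal term in the energy inequality from \cite{CCV}.
\item For non-homogeneous $K$, the Mellin transform is not available. We use instead that translating a function into the half-line lowers its energy, an idea that comes from Savar\'e \cite{Sa} (see \cite{BN} for the fractional Dirichlet problem). This gives a Rellich inequality for smooth data only, and a splitting argument extends the resulting decay to bounded data.
\end{itemize}
For stable operators, the one-dimensional Liouville theorem is that of \cite{DRVW}.

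\subsection{Outline}

Section \ref{s2} collects definitions and basic estimates. Section \ref{s3} contains the compactness result and Section \ref{s4} the Liouville theorems. The regularity estimates are proved in Section \ref{s5}, and the counterexamples in Section \ref{s6}.

\section{Preliminaries}\label{s2}

In this section we define solutions and record the estimates used later. We write $H=\{x_n>0\}$, $d=\operatorname{dist}(\cdot,\partial\Omega)$ and $\delta_zu(x)=u(x)-u(x+z)$. We also set
\[
h(t):=\int_{\min\{t,1\}}^1r^{-2s}dr,\qquad h_\Omega:=h(d)\one_{\Omega^c},\qquad \|w\|_{\gamma,r}:=\sup_{R\ge1}R^{-\gamma}\|w\|_{L^\infty(B_{Rr})}.
\]
We say that $w$ has \emph{growth} $\gamma$ if $\|w\|_{\gamma,1}<\infty$. Growth exponents are always in $[0,2s)$. By \eqref{class},
\begin{equation}\label{mom}
\int_{|z|<r}|z|^2K\le Cr^{2-2s},\quad \int_{|z|\ge r}|z|^\gamma K\le Cr^{\gamma-2s},\quad \int_{t\le|z|<1}|z|K\le C(1+h(t)).
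\end{equation}
The class \eqref{class} is invariant under rotations and under the scaling $K_r(A):=r^{2s}K(rA)$, and it is compact for vague convergence in $\R^n\setminus\{0\}$. The same holds for the subclass of stable measures and for the subclass in Theorem \ref{thm4}(b).

\subsection{Weak solutions}

Let $\chi_\Omega(x,z)=1$ if $x\in\Omega$ or $x+z\in\Omega$, and $\chi_\Omega(x,z)=0$ otherwise. Set
\[
\cE_\Omega(u,v):=\frac12\iint\chi_\Omega\,\delta_zu\,\delta_zv\,K(dz)\,dx,\qquad W(x):=K(\Omega-x).
\]
By Fubini's theorem, $\cE_\Omega$ is unchanged if $u$ is modified on a Lebesgue null set or on $\Omega^c\cap\{W=0\}$. Solutions of \eqref{NP} are taken to vanish on the latter set.

\begin{definition}\label{def}
(a) A function $u:\R^n\to\R$ solves \eqref{NP} if $u\in L^2(\Omega)$, $\cE_\Omega(u,u)<\infty$, and $\cE_\Omega(u,\varphi)=\int_\Omega f\varphi$ for all $\varphi$ with the same two properties.

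(b) Let $\Omega$ and $D$ be open, possibly unbounded, and let $w$ have growth $\gamma<2s$. We write $\cL_\Omega w=g$ in $D$ if $\int_{D'}\int_{|z|<1}\chi_\Omega|\delta_zw|^2K(dz)dx<\infty$ for all $D'\Subset D$, and $\cE_\Omega(w,\varphi)=\int g\varphi$ for all bounded $\varphi$ of finite energy with compact support in $D$.
\end{definition}

In case (b), $w(r\,\cdot)$ solves the problem for $K_r$ and $\Omega/r$ with right-hand side $r^{2s}g(r\,\cdot)$. Moreover, $Lw=g$ in $\Omega\cap D$ in the sense of distributions, and
\begin{equation}\label{ext}
W(x)w(x)=\int_{x+z\in\Omega}w(x+z)K(dz)+g(x)\qquad\text{for a.e. }x\in D\setminus\overline\Omega.
\end{equation}
The same identity holds with $g=0$ for solutions of \eqref{NP}, so these satisfy $\|u\|_{L^\infty(\R^n)}=\|u\|_{L^\infty(\Omega)}$.

We use the interior estimate from \cite[Section 2.4]{FR}. If $K$ satisfies \eqref{class}, $Lw=g$ in $B_1$, and $\beta,\gamma<2s$, then
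\begin{equation}\label{int}
\|w\|_{C^\beta(B_{1/2})}\le C\big(\|w\|_{\gamma,1}+\|g\|_{L^\infty(B_1)}\big).
\end{equation}

Three elementary facts will be used repeatedly.

\emph{Green's formula.} Let $\partial\Omega$ be Lipschitz in $D$. Let $\varphi\in C^2_b(\R^n)$, or let $\varphi$ be affine if $s>\frac12$. Define $\cL_\Omega\varphi$ pointwise as $L\varphi$ in $\Omega$ and $\cN_\Omega\varphi$ outside. By \eqref{mom}, $|\cL_\Omega\varphi|\le C(1+h_\Omega)$, and $h_\Omega\in L^q_{\rm loc}(D)$ for some $q>1$. Restricting $K$ to $\{|z|>\eps\}$ and letting $\eps\to0$, we see that this notation agrees with Definition \ref{def}(b). In the same way, $\cE_\Omega(w,\varphi)=\int w\,\cL_\Omega\varphi$ for $\varphi\in C_c^\infty(D)$.

\emph{Energy estimate.} If $\cL_\Omega w=g$ in $D$ and $\eta\in C_c^\infty(D)$, testing with $\eta^2w$ gives
\begin{equation}\label{cacc}
\cE_\Omega(\eta w,\eta w)=\int g\eta^2w+\frac12\iint\chi_\Omega\,w(x)w(x+z)(\delta_z\eta)^2K(dz)\,dx.
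\end{equation}

\emph{Density.} If $\Omega=H$, smooth test functions suffice. Indeed, let $\varrho$ be a mollifier supported in $H$ and $\varphi^\eps=\int\varphi(\cdot+\eps y)\varrho(y)dy$. Since $\chi_H(x,z)\le\chi_H(x+y,z)$ for $y\in H$, the continuity of translations in $L^2(K(dz)dx)$ gives $\cE_H(\varphi^\eps-\varphi,\varphi^\eps-\varphi)\to0$.

\subsection{Flat domains}

We say that $\Omega$ is \emph{$\delta$-flat in $B_R$} if it coincides there with $\{x_n>\phi(x')\}$, where $\phi(0)=0$ and $\operatorname{Lip}\phi\le\delta$.

\begin{lemma}\label{flat}
There are $c_0,c,\delta_0,C>0$, depending only on $n,s,\lambda,\Lambda$, with the following properties.
\begin{itemize}
\item[(a)] The sets $A_r:=\{|z|<r,\ z_n\ge c_0r\}$ satisfy $K(A_r)\ge c_0r^{-2s}$.
\item[(b)] If $\Omega$ is $\delta_0$-flat in $B_R$ and $x\in B_{cR}\setminus\overline\Omega$, then $cd(x)^{-2s}\le W(x)\le Cd(x)^{-2s}$.
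\item[(c)] If $\Omega$ is $\delta_0$-flat in $B_{10}$ and $x\in B_2\setminus\overline\Omega$, then
\[
\int_{x+z\in\Omega,\ |z|<1}z_n\,K(dz)\ge c\,h(d(x))-C.
\]
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{class}, \eqref{mom} and the symmetry of $K$,
\[
\lambda r^{2-2s}\le\int\min\{|z|,c_0r\}^2K(dz)+2r^2K(A_r)\le C(c_0r)^{2-2s}+2r^2K(A_r).
\]
This gives (a) for small $c_0$. If $\delta_0\le c_0/2$, then $x+A_r\subset\Omega$ whenever $r\ge5d(x)/c_0$ and $x+A_r\subset B_R$. This gives the lower bound in (b), and the upper bound follows from \eqref{class}.

For (c), integrate $\int_{A_r}z_nK(dz)\ge c_0^2r^{1-2s}$ against $dr/r$ over $5d(x)/c_0<r<1$. Each $z$ lies in $A_r$ only for $|z|<r\le|z|/c_0$. Hence the integral of $(z_n)_+$ in (c) is at least $c\,h(d(x))-C$. On the other hand, $x+z\in\Omega$ implies $|z|\ge d(x)$ and $z_n\ge-\delta_0|z|$. So the integral of $(z_n)_-$ is at most $C\delta_0(1+h(d(x)))$, and we choose $\delta_0$ small.
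\end{proof}

\section{Compactness}\label{s3}

The next result takes the place of a boundary H\"older estimate in all our limiting arguments.

\begin{proposition}\label{comp}
Let $K_j$ satisfy \eqref{class}, and let $\Omega_j$ be $\delta_j$-flat in $B_{R_j}$, where $\delta_j\to0$ and $R_j\to\infty$. Assume that, for the measures $K_j$,
\[
\cL_{\Omega_j}w_j=g_j\ \text{ in }B_{R_j},\qquad \|w_j\|_{\gamma,1}\le M,\qquad |g_j|\le M+\delta_jh_{\Omega_j}.
\]
Along a subsequence, $K_j\to K$ vaguely, $w_j\to w$ weakly-$*$ in $L^\infty_{\rm loc}$, and $g_j\to g$ in distributions. Moreover:
\begin{itemize}
\item[(a)] $\cL_Hw=g$ in $\R^n$, and the energy on any open set of pairs $(x,z)$ is lower semicontinuous along the sequence.
\item[(b)] If $w=0$ in $H$, then $\|w_j\|_{L^\infty(\Omega_j\cap B_R)}\to0$ for every $R$.
\item[(c)] If in addition $|g_j|\le\delta_j(1+h_{\Omega_j})$, then $\|w_j\|_{L^\infty(B_R)}\to0$ for every $R$.
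\end{itemize}
\end{proposition}

\begin{proof}
\textbf{Step 1: the limit equation.} By \eqref{cacc} and \eqref{mom}, the energies of the $w_j$ are locally bounded. Let $\Phi(x,z)$ be continuous, with compact support in the open set $\{z\ne0,\ \chi_H=1\}$. For large $j$ we have $\chi_{\Omega_j}=1$ on this support, and
\[
\iint\delta_zw_j\,\Phi\,K_j(dz)dx=\int w_j(x)\int\big(\Phi(x,z)-\Phi(x-z,z)\big)K_j(dz)\,dx.
\]
The right-hand side converges to the same expression for $w$ and $K$, and $\iint\Phi^2K_j\to\iint\Phi^2K$. Lower semicontinuity follows by duality.

Now let $\varphi\in C_c^\infty(\R^n)$. We have $\cL_{\Omega_j}\varphi(x)\to\cL_H\varphi(x)$ if $x_n>0$. The same holds if $x_n<0$ and $K(\{z_n=-x_n\})=0$, and this excludes only countably many values of $x_n$. These functions are bounded in $L^q_{\rm loc}$ for some $q>1$. By \eqref{mom}, for large $R$,
\[
\int_{|x|>R}|x|^\gamma|\cL_{\Omega_j}\varphi|\,dx\le CR^{\gamma-2s}.
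\]
Thus we can pass to the limit in $\int w_j\cL_{\Omega_j}\varphi=\int g_j\varphi$. By density, (a) follows.

\textbf{Step 2: a barrier.} Let $\zeta_0(x)=1+Nx_n-|x|^2$, with $N\ge1$ to be chosen, and let $B^*=\{\zeta_0>0\}\subset B_{N+1}$. Take $\zeta\in C^2_b(\R^n)$ with $\zeta=\zeta_0$ in $B_{N+3}$ and $\zeta\le0$ outside $B^*$.

Let $\Omega$ be $\delta$-flat in a large ball, with $\delta\le\min\{\delta_0,1/N\}$. If $x\in B^*\setminus\overline\Omega$, then $|x|^2<1+|x|$, so $|x|<2$. By Taylor's formula, Lemma \ref{flat}(c) and \eqref{mom},
\[
\cN_\Omega\zeta(x)\le-\int_{x+z\in\Omega,\ |z|<1}(Nz_n-4|z|)K(dz)+C_N\le-(cN-C)h(d(x))+C_N .
\]
We fix $N$ with $cN-C\ge1$. Then there is a constant $C_1$ such that
\begin{equation}\label{bar}
\cL_\Omega\zeta\le C_1-h_\Omega\qquad\text{in }B^*.
\end{equation}

\textbf{Step 3: proof of (b).} By \eqref{int}, $w_j\to0$ locally uniformly in $H$. By a covering argument, and since we may replace $w_j$ by $-w_j$, it suffices to show for each $x_0\in\partial H$ that
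\[
m:=\lim_{r\to0}\ \limsup_{j\to\infty}\ \operatorname*{ess\,sup}_{B_r(x_0)}w_j\le0.
\]
Suppose that $m>0$. Let $\tau>0$ be small and $k=(1+\tau/2)m$. Choose $r_1>0$ with $w_j\le k$ in $B_{r_1}(x_0)$ for large $j$. Take $x_j\in\partial\Omega_j$ with $x_j\to x_0$. For $\rho\ll r_1$ define
\[
F(x):=w_j(x_j+\rho x)-k+\tau m\zeta(x),\qquad \varphi:=F_+\one_{B^*}.
\]
For the rest of this step, $K$ and $\Omega$ denote the correspondingly rescaled measure and domain. We have $F\le0$ in $B_{r_1/(2\rho)}\setminus B^*$, so $\varphi$ is an admissible test function. Since $\rho^{2s}h(\rho t)\le1+h(t)$, the equation and \eqref{bar} give, for large $j$,
\begin{equation}\label{up}
\begin{aligned}
\cE_\Omega(F,\varphi)&\le\int\varphi\,\big[M\rho^{2s}+\delta_j(1+h_\Omega)+\tau m(C_1-h_\Omega)\big]\\
&\le\big(M\rho^{2s}+\delta_j+\tau mC_1\big)\int\varphi.
\end{aligned}
\end{equation}
On the other hand, $\varphi\,(F-\varphi)=0$, and therefore
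\[
\cE_\Omega(F,\varphi)\ge\cE_\Omega(F-\varphi,\varphi)=-\int\varphi(x)\int\chi_\Omega\,(F-\varphi)(x+z)K(dz)\,dx.
\]
We estimate the inner integral for $x\in B^*$. In $B_{r_1/(2\rho)}$ we have $F-\varphi\le0$. The complement of this ball contributes at most $C(r_1)\rho^{2s}$, by the growth of $w_j$.

Let $R=(N+2)/c_0$. The sets $x+A_R$ with $x\in B^*$ lie in a fixed compact subset of $\{y_n\ge1\}$. On this set $w_j(x_j+\rho\,\cdot)\to0$ uniformly, so $F\le-m/2$ there if $\tau\|\zeta\|_\infty\le\frac14$ and $j$ is large. With $c_1=c_0R^{-2s}$, Lemma \ref{flat}(a) yields
\begin{equation}\label{low}
\cE_\Omega(F,\varphi)\ge\big(\tfrac12c_1m-C(r_1)\rho^{2s}\big)\int\varphi.
\end{equation}
We choose first $\tau\le c_1/(4C_1)$, then $\rho$ small, and then $j$ large. Now \eqref{up} and \eqref{low} force $\varphi=0$. Since $\zeta\ge\frac34$ near the origin, we get $w_j\le(1-\tau/4)m$ in a fixed ball around $x_0$ for all large $j$. This contradicts the definition of $m$.

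\textbf{Step 4: proof of (c).} Let $R'\ge2R\ge2$. By \eqref{ext} and Lemma \ref{flat}(b), for large $j$ and a.e. $x\in B_R\setminus\Omega_j$,
\[
|w_j(x)|\le\|w_j\|_{L^\infty(\Omega_j\cap B_{R'})}+Cd(x)^{2s}\big(M(R')^{\gamma-2s}+\delta_j(1+h(d(x)))\big).
\]
The function $t^{2s}h(t)$ is bounded. We conclude by letting $j\to\infty$ and then $R'\to\infty$.
\end{proof}

We will combine this proposition with the following observation. Let $\theta\in(0,1)$, and let $P$ be a polynomial of degree at most $\min\{1,\gamma\}$. Then
\begin{equation}\label{step}
\|w\|_{\gamma,1}\le1\ \text{ and }\ \|w-P\|_{L^\infty(B_1)}\le\theta^\gamma\quad\Longrightarrow\quad\|w-P\|_{\gamma,\theta}\le C_0\theta^\gamma,
\end{equation}
with an absolute constant $C_0$. Indeed, $|P|\le2$ in $B_1$, so $\|w-P\|_{\gamma,1}\le C_0$.

\section{Liouville theorems}\label{s4}

In this section we classify the solutions of $\cL_Hw=0$ in $\R^n$. We first treat dimension one.

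\subsection{Stable operators in 1D}

In dimension one, every stable operator is a multiple of the fractional Laplacian. Let $B_0$ be the smallest real part of a solution of
\[
\frac{\Gamma(2s-\beta)\Gamma(1+\beta)}{\Gamma(2s)}=\frac{\sin\pi(s-\beta)}{\sin\pi s},\qquad \operatorname{Re}\beta>\max\{0,2s-1\}.
\]

\begin{theorem}[{\cite[Proposition 1.4 and Theorem 5.6]{DRVW}}]\label{mellin}
We have $B_0>\min\{2s,s+\frac12\}$. If $n=1$, $K(dz)=|z|^{-1-2s}dz$, and $\cL_Hw=0$ in $\R$ with growth $\gamma<\min\{2s,B_0\}$, then $w$ is constant.
\end{theorem}

\subsection{General operators in 1D}

\begin{theorem}\label{1D}
Let $n=1$, let $K$ satisfy \eqref{class}, and let $\cL_Hw=0$ in $\R$. If $w$ has growth $\beta<s$, then $w$ is constant. If moreover
\begin{equation}\label{below}
K(dz)\ge\lambda|z|^{-1-2s}dz,
\end{equation}
then the same holds for growth $\beta\le s+\alpha$, where $\alpha>0$ depends only on $s,\lambda,\Lambda$.
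\end{theorem}

\begin{proof}
Fix $\gamma=3s/2$ and set $\Theta_w(r):=\inf_{c\in\R}\|w-c\|_{\gamma,r}$. This quantity is subadditive in $w$ and nondecreasing in $r$. We put $q=\infty$ for the first statement. For the second, we put $q=2$ and consider only measures satisfying \eqref{below}. Let $\mathcal S$ be the set of all $w$ such that, for some admissible $K$,
\[
\|w\|_{\gamma,1}\le1\qquad\text{and}\qquad|\cL_Hw|\le1\ \text{ in }(-4,4).
\]
The main point is the estimate
\begin{equation}\label{claim}
\big\|r^{-s}\Theta_w(r)\big\|_{L^q((0,1),\,dr/r)}\le C\qquad\text{for all }w\in\mathcal S.
\end{equation}

\textbf{Step 1: a Rellich inequality.} Define
\[
G_v(t):=\int_0^t\int_0^\infty|v(x)-v(x-z)|^2K(dz)\,dx,
\]
so that $\cE_H(v,v)=G_v(\infty)$. Let $V$ be the Hilbert space with squared norm $J(v)=\cE_H(v,v)+\|v\|^2_{L^2(\R)}$. Truncation, cutoff and the mollification of Section \ref{s2} show that $C_c^\infty(\R)$ is dense in $V$.

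For $f\in L^1(\R)\cap L^\infty(\R)$, let $v=\cR f\in V$ be the solution of $\cL_Hv+v=f$ in $\R$. Testing with $(\pm v-\|f\|_\infty)_+$ gives $\|v\|_\infty\le\|f\|_\infty$. For $t>0$ let $v_t=v(\cdot+t)$. Then
\[
J(v)-G_v(t)=J(v_t)=J(v)+2\int f\,(v_t-v)+J(v_t-v).
\]
Hence, if $\|f\|_\infty+\|f'\|_{L^1}\le A$,
\begin{equation}\label{rellich}
G_v(t)\le2\Big|\int v\,\big(f(\cdot-t)-f\big)\Big|\le2A^2t\qquad\text{for all }t>0.
\end{equation}

\textbf{Step 2: smooth data.} We show that $v=\cR f$ as in \eqref{rellich} satisfies the bound in \eqref{claim} with constant $CA$.

Fix $\theta\in(0,1)$ with $C_0\theta^\gamma\le\frac12\theta^s$. We claim that there is $\delta>0$ with the following property. Suppose that $\|w\|_{\gamma,1}\le1$, that $|\cL_Hw|\le\delta$ in $(-1/\delta,1/\delta)$, and that
\[
\text{either}\quad G_w(1/\delta)\le\delta^2\quad\text{or}\quad\inf_c\|w-c\|_{L^2(-1/\delta,0)}\le\delta .
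\]
Then $\Theta_w(\theta)\le\frac12\theta^s$.

By Proposition \ref{comp} and \eqref{step}, it suffices to check that any limit $w$ of such functions, as $\delta\to0$, is constant. In the first case $w$ has zero energy. It is continuous in $H$, and the support of $K$ accumulates at $0$, so $w$ is constant in $H$. By \eqref{ext} it is constant in $\R$. In the second case $w$ is constant in $\R\setminus H$. Then $\cE_H(w,\cdot)=\cE_\R(w,\cdot)$, so $Lw=0$ in all of $\R$. Applying \eqref{int} at large scales, with an exponent in $(\gamma,2s)$, we find that $w$ is affine and hence constant. The claim follows.

Since $|\cL_Hv|\le2A$, rescaling the claim gives, for $r\le1$,
\begin{equation}\label{dec}
\Theta_v(\theta r)\le\tfrac12\theta^s\,\Theta_v(r)+CAr^{2s}+C\min\{a_1(r),a_2(r)\},
\end{equation}
where
\[
a_1(r)^2=r^{2s-1}G_v(r/\delta),\qquad a_2(r)^2=\inf_c\frac1r\int_{-r/\delta}^0|v-c|^2 .
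\]
By \eqref{rellich}, $a_1(r)\le CAr^s$. Iterating \eqref{dec} gives $\Theta_v(r)\le CAr^s$, which is the case $q=\infty$. In particular, $v(0)=\lim_{x\downarrow0}v(x)$ exists.

Under \eqref{below}, we divide \eqref{rellich} by $t$ and let $t\to0$. Fatou's lemma gives
\[
\int_0^\infty|v(-z)-v(0)|^2z^{-1-2s}dz\le CA^2.
\]
By Fubini's theorem, $\int_0^1r^{-2s}a_2(r)^2\,dr/r\le CA^2$. We now divide \eqref{dec} by $(\theta r)^s$, take $L^2(dr/r)$ norms over $(r_*,1)$, absorb the first term on the right, and let $r_*\to0$. This proves the case $q=2$.

\textbf{Step 3: bounded data.} Let $w\in\mathcal S$, and let $\eta\in C_c^\infty(-2,2)$ with $\eta=1$ in $[-1,1]$. Then $\cL_H(\eta w)=\eta\cL_Hw+Q$, where
\[
Q(x)=\mathrm{p.v.}\int\chi_H\,w(x+z)\,\delta_z\eta(x)K(dz).
\]
For $x\le\frac12$ and for $x\ge3$, only jumps of length at least $\frac12$ contribute to $Q$. For $\frac12\le x\le3$, the integral is bounded by \eqref{int} with an exponent larger than $2s-1$. Also $|Q(x)|\le CK([-2,2]-x)$ for $|x|\ge3$. Hence $\eta w=\cR f$ with $\|f\|_{L^1}+\|f\|_{L^\infty}\le C$.

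Let $N\ge2$ be large, let $f_\eps$ be a standard mollification of $f$, and split
\[
\eta w=\cR f_\eps+\tilde w,\qquad\tilde w:=\cR(f-f_\eps).
\]
We claim that there is $\eps=\eps(N)>0$, independent of $w$ and $K$, such that $|\tilde w|\le N^{-2s}$ in $(0,1)$. To see this, consider any sequence of such functions with $\eps_j\to0$. The $\tilde w_j$ are bounded in $L^\infty$, in $L^2$ and in energy, and $f_j-(f_j)_{\eps_j}\to0$ in distributions. By Proposition \ref{comp}(a), a weak limit lies in $V$ and solves $\cL_H\tilde w+\tilde w=0$, so it vanishes. The claim follows from Proposition \ref{comp}(b).

Both $\tilde w$ and $\cL_H\tilde w$ are bounded by a constant $C$ independent of $N$. By \eqref{ext} and Lemma \ref{flat}(b), it follows that $|\tilde w(x)|\le C\min\{1,N^{-2s}+|x|^{2s}\}$ in $\R$. Therefore
\[
\hat w:=cN^\gamma\,\tilde w(\cdot/N)\in\mathcal S
\]
for some $c>0$ independent of $N$. Since $\Theta_{(1-\eta)w}(r)\le Cr^\gamma$, we obtain
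\[
\Theta_w(r)\le Cr^\gamma+\Theta_{\cR f_\eps}(r)+CN^{-\gamma}\,\Theta_{\hat w}(Nr).
\]
Let $S(r_*)<\infty$ be the supremum over $\mathcal S$ of the norm in \eqref{claim}, taken over $(r_*,1)$. We use the last inequality and Step 2 for $r<1/N$, and the bound $\Theta_w\le1$ for $r\ge1/N$. This gives
\[
S(r_*)\le C_N+CN^{s-\gamma}S(r_*).
\]
We fix $N$ with $CN^{s-\gamma}\le\frac12$ and let $r_*\to0$. This proves \eqref{claim}.

\textbf{Step 4: conclusion.} Let $\cL_Hw=0$ in $\R$, with growth $\beta\le\gamma$, and suppose that $w$ is not constant. For each $R\ge1$ we have $\Theta_w(R)\le CR^\beta$, and $(w(R\,\cdot)-c)/\Theta_w(R)\in\mathcal S$ for a suitable $c$. If $\beta<s$, then \eqref{claim} with $q=\infty$ gives $\Theta_w(1)\le CR^{\beta-s}\to0$, a contradiction.

Under \eqref{below}, the case $q=2$ provides $r_*>0$ such that for each $R\ge1$ there is $r\in[r_*,\frac12]$ with $\Theta_w(rR)\le\frac12r^s\Theta_w(R)$. Choose $\alpha\in(0,s/2]$ with $r_*^{2\alpha}\ge\frac12$. Iterating, we get $\Theta_w(1)\le CR^{-s-2\alpha}\Theta_w(R)$. This tends to zero as $R\to\infty$ if $\beta\le s+\alpha$, again a contradiction.
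\end{proof}

\subsection{The half-space}

\begin{theorem}\label{liou}
Let $K$ satisfy \eqref{class}, and let $\cL_Hw=0$ in $\R^n$ with growth $\gamma$.
\begin{itemize}
\item[(a)] If $\gamma<s$, then $w$ is constant.
\item[(b)] If $K(dz)\ge\lambda|z|^{-n-2s}dz$ and $\gamma\le s+\alpha$, then $w$ is constant. Here $\alpha\in(0,1-s)$ depends only on $n,s,\lambda,\Lambda$.
\item[(c)] Let $K$ be stable and $\gamma<\min\{2s,B_0\}$. If $\gamma<1$, then $w$ is constant. If $\gamma\ge1$, then $w=c+b\cdot x$ with $b\cdot\g(e_n)=0$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\psi$ be a real Schwartz function on $\R^{n-1}$ with $\hat\psi\in C_c^\infty(\R^{n-1}\setminus\{0\})$, and let $v$ be the convolution of $w$ and $\psi$ in $x'$. By \eqref{cacc}, the local energies of the horizontal translates of $w$ grow at most polynomially. Hence $v$ is a solution with growth $\gamma$.

Suppose that $v\ne0$. Choose $R_j\ge j$ with
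\[
R_j^{-\gamma}\|v\|_{L^\infty(B_{R_j})}\ge\tfrac12\sup_{R\ge j}R^{-\gamma}\|v\|_{L^\infty(B_R)},
\]
and set $v_j=v(R_j\,\cdot)/\|v\|_{L^\infty(B_{R_j})}$. These are solutions for the measures $K_{R_j}$, with $\|v_j\|_{\gamma,1}\le2$ and $\|v_j\|_{L^\infty(B_1)}=1$. Their Fourier transforms in $x'$ are supported in $\{|\xi'|\ge cR_j\}$, so $v_j\to0$ weakly. This contradicts Proposition \ref{comp}(c).

Thus $v=0$ for all such $\psi$, and $w$ is a polynomial in $x'$ of degree at most $\gamma<2$:
\[
w=w_0(x_n)+\sum_{i<n}x_iw_i(x_n).
\]
If $\gamma<1$, the $w_i$ with $i\ge1$ vanish. In any case, $w_i=w(\cdot+e_i)-w$ is a solution.

A solution that depends only on $x_n$ solves the one-dimensional problem for the image of $K$ under $z\mapsto z_n$, as one sees by testing with products $\eta(x')\varphi(x_n)$. This image measure satisfies \eqref{class}. It is stable if $K$ is, and in case (b) it satisfies \eqref{below} with a smaller $\lambda$. Hence Theorems \ref{mellin} and \ref{1D} settle all cases with $\gamma<1$.

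In the remaining case $K$ is stable and $s>\frac12$, and by Theorem \ref{mellin} each $w_i$ with $i\ge1$ is a constant $b_i$. For any $P=c+b\cdot x$ we have $LP=0$. For $x_n=-d<0$,
\begin{equation}\label{NP-flat}
\cN_HP(x)=-\int_{\omega_n>0}b\cdot\omega\int_{d/\omega_n}^\infty\rho^{-2s}d\rho\,\mu(d\omega)=-\frac{d^{1-2s}}{2s-1}\,b\cdot\g(e_n).
\end{equation}
Choose $b_n$ so that $b\cdot\g(e_n)=0$. Then $w-b\cdot x$ is a solution depending only on $x_n$, so it is constant.
\end{proof}

\section{Boundary regularity}\label{s5}

In this section we prove Theorems \ref{thm1}, \ref{thm3} and \ref{thm4}(a),(b). They reduce to two cases.
\begin{itemize}
\item[(A)] $\partial\Omega\in C^1$ and $0<\beta<\gamma<1$, where $\gamma$ is an exponent for which Theorem \ref{liou} applies to the class of measures under consideration.
\item[(B)] $\partial\Omega\in C^{1,1}$, $K$ is stable and satisfies \eqref{kappa}, and $1<\beta=s+\frac{1+\kappa}2<\gamma<\min\{2s,B_0\}$.
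\end{itemize}
By Theorem \ref{mellin}, case (A) covers Theorem \ref{thm1}(a), and case (B) with $\kappa=0$ covers Theorem \ref{thm1}(b). For $p\in\partial\Omega$, let $\cP_p$ be the space of constants in case (A). In case (B), let it be the space of functions $c+b\cdot x$ with $b\cdot\g(\nu(p))=0$.

\subsection{Affine functions in curved domains}

Assume (B). For $x\notin\overline\Omega$ close to $\partial\Omega$, let $\bar x$ be the nearest boundary point. Set $\bar\nu=\nu(\bar x)$ and $H_x=\{y:(y-\bar x)\cdot\bar\nu>0\}$.

\begin{lemma}\label{affine}
For every $\omega\in\mathbb S^{n-1}$, with $d=d(x)$,
\begin{equation}\label{ray}
\int_{\{\rho>0:\ x+\rho\omega\in\Omega\triangle H_x\}}\rho^{-2s}d\rho\le C\big(|\omega\cdot\bar\nu|+\sqrt d\,\big)^{1-2s}.
\end{equation}
Moreover, there is $r_1>0$ such that, if $p\in\partial\Omega$, $P\in\cP_p$ and $x\in B_{r_1}(p)\setminus\overline\Omega$, then
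\begin{equation}\label{err}
|\cN_\Omega P(x)|\le C|\nabla P|\,|x-p|^{\beta-1}d^{1-2s}.
\end{equation}
\end{lemma}

\begin{proof}
Let $t=\omega\cdot\bar\nu$. By the interior and exterior ball conditions, every $\rho$ in the domain of integration satisfies $\rho\ge d$ and $|\rho t-d|\le C_2\rho^2$. Put $\rho_0=\sqrt{d/(2C_2)}$.

If $\rho\ge\rho_0$, then $|t|\le C\rho$. These values of $\rho$ are thus at least $c(|t|+\sqrt d)$, and their contribution is as claimed. If $\rho<\rho_0$, then $d/2\le\rho t\le3d/2$. Hence $t\ge c\sqrt d$, and $\rho$ lies in an interval of length $Cd^2t^{-3}$ around $d/t$. These values contribute at most $Cd^{2-2s}t^{2s-3}\le Ct^{1-2s}$. This proves \eqref{ray}.

We have $\kappa<2s-1$ because $\beta<2s$. Integrating \eqref{ray} and using \eqref{kappa} on dyadic ranges of $|\omega\cdot\bar\nu|$, we get
\[
|\cN_\Omega P(x)-\cN_{H_x}P(x)|\le C|\nabla P|\,d^{(1+\kappa-2s)/2}=C|\nabla P|\,d^{\beta-1}d^{1-2s}.
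\]
The map $\g$ is H\"older continuous with exponent $2s-1$. So \eqref{NP-flat} gives
\begin{equation}\label{err-flat}
|\cN_{H_x}P(x)|\le Cd^{1-2s}\big|\nabla P\cdot(\g(\bar\nu)-\g(\nu(p)))\big|\le C|\nabla P|\,|x-p|^{2s-1}d^{1-2s}.
\end{equation}
Since $d\le|x-p|$ and $\beta<2s$, these two bounds imply \eqref{err}.
\end{proof}

\subsection{An expansion at boundary points}

\begin{proposition}\label{exp}
Assume \textup{(A)} or \textup{(B)}, and let $u$ be a bounded solution of \eqref{NP} with $M_{u,f}\le1$. For every $p\in\partial\Omega$ there is $P_p\in\cP_p$, with $|P_p(p)|+|\nabla P_p|\le C$, such that
\[
|u(x)-P_p(x)|\le C|x-p|^\beta\qquad\text{for a.e. }x\in\R^n.
\]
\end{proposition}

\begin{proof}
We may assume that $p=0$ and $\nu(p)=e_n$. Fix $\theta\in(0,1)$ with $C_0\theta^\gamma\le\frac12\theta^\beta$.

\textbf{Step 1.} We claim that there are $\delta,r_0>0$, independent of $p$ and $K$, with the following property. Suppose that $r\le r_0$ and that, for the measure $K_r$,
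\[
\|w\|_{\gamma,1}\le1,\qquad|\cL_{\Omega/r}w|\le\delta(1+h_{\Omega/r})\ \text{ in }B_{1/\delta}.
\]
Then $\|w-P\|_{L^\infty(B_1)}\le\theta^\gamma$ for some $P\in\cP_0$.

If not, there is a sequence of counterexamples $w_j$ with $\delta_j,r_j\to0$. By Proposition \ref{comp}(a) and Theorem \ref{liou}, a subsequence converges weakly to a constant or, in case (B), to an affine function $P$ with $\nabla P\cdot\g(e_n)=0$ for the limit measure. In case (A) we take $P_j=P$.

In case (B) the conormal vectors converge. So we can choose $P_j\to P$, with $P_j$ in the space $\cP_0$ of the $j$-th problem. By \eqref{err} and scaling,
\[
|\cN_{\Omega/r_j}P_j|\le C(r_j|x|)^{\beta-1}(1+h_{\Omega/r_j})\qquad\text{for exterior points }x\in B_{r_1/r_j}.
\]
In both cases Proposition \ref{comp}(c) applies to $w_j-P_j$, in balls whose radii tend to infinity slowly enough. Hence $w_j-P_j\to0$ uniformly in $B_1$, a contradiction.

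\textbf{Step 2.} In case (B) we may assume that $r_0\le\delta r_1$. Let $\rho_k=\theta^kr_0$ and $P^0=0$. Given $P^k\in\cP_0$ with gradient $b_k$, set
\[
E_k:=\|u-P^k\|_{\gamma,\rho_k},\qquad D_k:=E_k+C_3\big(\rho_k^{2s}+|b_k|\rho_k^\beta\big).
\]
We have $\cL_\Omega(u-P^k)=f\one_\Omega-\one_{\Omega^c}\cN_\Omega P^k$. By \eqref{err}, the function $w=(u-P^k)(\rho_k\,\cdot)/D_k$ satisfies the hypotheses of Step 1, provided that $C_3=C_3(\delta)$ is large. With the resulting $P$ we put $P^{k+1}=P^k+D_kP(\cdot/\rho_k)$. By \eqref{step},
\[
E_{k+1}\le\tfrac12\theta^\beta D_k,\qquad|P^{k+1}(0)-P^k(0)|+\rho_k|b_{k+1}-b_k|\le CD_k.
\]
Let $m_k=1+\max_{i\le k}|b_i|$. The first inequality gives
\[
\rho_{k+1}^{-\beta}E_{k+1}\le\tfrac12\rho_k^{-\beta}E_k+Cm_k,
\]
and hence $D_k\le Cm_k\rho_k^\beta$. In case (A) we have $m_k=1$. In case (B), the second inequality gives $m_{k+1}\le(1+C\rho_k^{\beta-1})m_k$, so $m_k\le C$.

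Thus $D_k\le C\rho_k^\beta$. It follows that $P^k$ converges to some $P_p\in\cP_0$, and that $|u-P_p|\le C\rho_k^\beta$ in $B_{\rho_k}$. For $|x|\ge r_0$ the estimate holds because $u$ is bounded.
\end{proof}

\subsection{Proof of the regularity results}

\begin{proof}[Proof of Theorems \textup{\ref{thm1}}, \textup{\ref{thm3}} and \textup{\ref{thm4}(a),(b)}]
\textbf{Step 1: bounded solutions.} Assume that $M_{u,f}\le1$. Let $x\in\Omega$, let $d=d(x)$, and let $p$ be a nearest boundary point. We apply \eqref{int} to $(u-P_p)(x+d\,\cdot)$. By Proposition \ref{exp},
\[
[u]_{C^\beta(B_{d/2}(x))}\le C,\qquad|u(x)-P_p(x)|\le Cd^\beta,
\]
and in case (B) also $|\nabla u(x)-\nabla P_p|\le Cd^{\beta-1}$.

For $p,p'\in\partial\Omega$ we have $|P_p-P_{p'}|\le C|p-p'|^\beta$ in $B_{|p-p'|}(p)$. In case (B) this gives $|\nabla P_p-\nabla P_{p'}|\le C|p-p'|^{\beta-1}$.

Now let $x,y\in\Omega$. If $|x-y|<d(x)/2$, we use the interior bound. Otherwise, we compare $x$ and $y$ with their nearest boundary points. We obtain $\|u\|_{C^\beta(\overline\Omega)}\le C$. In case (B), $\nabla u(p)=\nabla P_p$ is orthogonal to $\g(\nu(p))$.

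\textbf{Step 2: every solution is bounded.} For $g\in L^\infty(\Omega)$, let $Tg$ be the solution $v$ of \eqref{NP} with right-hand side $g-v$, given by the Riesz representation theorem. Testing with truncations gives $\|Tg\|_\infty\le\|g\|_\infty$. By Step 1, $T$ is compact on $L^\infty(\Omega)$.

Hence $Z=\ker(I-T)$ is finite dimensional, and it consists of the bounded functions of zero energy. The range of $I-T$ has codimension $\dim Z$. It is orthogonal to $Z$ because $T$ is symmetric, so it equals $Z^\perp\cap L^\infty(\Omega)$.

Let $u$ be any solution of \eqref{NP}. Testing with elements of $Z$ shows that $f\in Z^\perp$, so $f=(I-T)g$ for some bounded $g$. Then $Tg$ is a bounded solution of \eqref{NP}, and $u-Tg$ has zero energy. The truncations of $u-Tg$ belong to $Z$ and converge to it in $L^2(\Omega)$. Since $\dim Z<\infty$, we conclude that $u-Tg\in Z$. Thus $u$ is bounded.
\end{proof}

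\section{Optimality}\label{s6}

It remains to prove Theorems \ref{thm2} and \ref{thm4}(c). In this section $n\ge2$, $s>\frac12$ and $\Omega=B_1$.

\subsection{Grazing jumps}

\begin{proof}[Proof of Theorem \textup{\ref{thm2}(a)}]
We may assume that $\beta<2s$ and $\partial_eu(p)>0$. Suppose that $u\in C^\beta(\overline\Omega)$. Choose $p_j\in\partial\Omega$ with $p_j\to p$ and $t_j:=e\cdot\nu(p_j)>0$, and let $r_j=t_j^2$. Let $P_j=P_{p_j}$ be the first order Taylor polynomial of $u$ at $p_j$, with gradient $b_j\to\nabla u(p)$. Define
\[
w_j(x):=r_j^{-s-\frac12}(u-P_j)(p_j+r_jx).
\]
By Proposition \ref{exp} with $\kappa=0$, we have $|w_j(x)|\le C|x|^{s+\frac12}$. Since $\beta>s+\frac12$, we have $w_j\to0$ in the half-space $\{x\cdot\nu(p)>0\}$. We claim that
\begin{equation}\label{neg}
\limsup_{j\to\infty}w_j(x)<0\qquad\text{for a.e. }x\text{ with }x\cdot\nu(p)<0.
\end{equation}

Fix such an $x$, let $y=p_j+r_jx$, and let $d$, $\bar\nu$, $H_y$ be as in Lemma \ref{affine} for the point $y$. The constants below may depend on $x$. We have $d\asymp r_j$ and $\bar\nu=\nu(p_j)+O(r_j)$, so $e\cdot\bar\nu\asymp t_j$. Since $\Omega\subset H_y$, identity \eqref{ext} gives
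\begin{align*}
W(y)(u-P_j)(y)={}&\int_{y+z\in\Omega}(u-P_j)(y+z)K(dz)-\cN_{H_y}P_j(y)\\
&-\int_{y+z\in H_y\setminus\Omega}b_j\cdot z\,K(dz).
\end{align*}
The first term on the right is $O(r_j^{\beta-2s})$ by \eqref{mom}. The second is $O(1)$ by \eqref{err-flat}. Both are therefore $o(r_j^{1/2-s})$. We split the third term according to the direction $\omega$ of $z$.
\begin{itemize}
\item By \eqref{ray}, the directions $\omega\ne\pm e$ contribute at most
\[
Cd^{\frac12-s}\int_{\omega\ne\pm e}\Big(1+\frac{|\omega\cdot\bar\nu|}{\sqrt d}\Big)^{1-2s}\mu(d\omega)=o\big(r_j^{\frac12-s}\big).
\]
Here we used dominated convergence and $\mu(p^\perp\setminus\{\pm e\})=0$.
\item The ray from $y$ in the direction $-e$ does not meet $H_y$.
\item The point $y+\rho e$ lies in $H_y$ for $\rho>d/(e\cdot\bar\nu)$, and it lies outside $B_1$ for $\rho\ge2|y|\,e\cdot\bar\nu$. Both thresholds are comparable to $t_j$. Hence the direction $e$ contributes to the integral at least
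\[
\mu(\{e\})\,(b_j\cdot e)\int_{Ct_j}^\infty\rho^{-2s}d\rho\ge c\,r_j^{\frac12-s}.
\]
\end{itemize}
Since $W(y)\asymp r_j^{-2s}$, we obtain $(u-P_j)(y)\le-c\,r_j^{s+1/2}$ for large $j$. This proves \eqref{neg}.

Now let $\varphi\ge0$ be a nonzero smooth function with compact support in $\{x\cdot\nu(p)>0\}$. The equation in $\Omega$ gives
\[
\int w_j\,L\varphi=r_j^{s-\frac12}\int f(p_j+r_jx)\varphi(x)\,dx\to0.
\]
On the other hand, $|x|^{s+1/2}L\varphi$ is integrable. In $\{x\cdot\nu(p)<0\}$ we have $L\varphi\le0$, with strict inequality on a set of positive measure. By \eqref{neg} and Fatou's lemma, $\liminf_j\int w_jL\varphi>0$. This is a contradiction.
\end{proof}

The two remaining results need solutions with nontrivial boundary values.

\begin{lemma}\label{trace}
If $K$ satisfies \eqref{class} and $K(dz)\ge\lambda|z|^{-n-2s}dz$, then there are $f\in C^\infty(\overline{B_1})$ and a solution of \eqref{NP} that is not constant on $\partial B_1$.
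\end{lemma}

\begin{proof}
The energy controls the $H^s(B_1)$ norm modulo constants. Thus the functions of finite energy, modulo constants, form a Hilbert space, on which the trace is continuous because $s>\frac12$. In particular, \eqref{NP} is solvable for every smooth $f$ with zero mean. These solutions are dense in that space, since a function orthogonal to all of them is constant in $B_1$, and hence, by \eqref{ext} applied to a function of zero energy, constant in $\R^n$. More precisely, if $v$ is orthogonal to all of them, we first subtract its constant value in $B_1$; then $\cE_\Omega(v,v)=\int_{\Omega^c}Wv^2$, and $v$ is orthogonal to every function satisfying \eqref{ext} with $g=0$. So the solutions are dense in the closed subspace of functions satisfying \eqref{ext} with $g=0$, and this is the only density we use.

This subspace contains the extension by \eqref{ext} of $x_1|_{B_1}$, whose energy is at most that of any smooth bounded extension. Its trace is not constant. Hence some solution has a non-constant trace.
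\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm2}(b)}]
Let $(\omega_k)$ be a dense sequence of pairwise non-parallel unit vectors. Let $\mu$ be the surface measure plus $\sum_k2^{-k}(\delta_{\omega_k}+\delta_{-\omega_k})$, and let $u\in C^\beta(\overline{B_1})$ be a solution.

The points of $\partial B_1\cap\omega_k^\perp$ that are orthogonal to no other $\omega_l$ are dense in $\partial B_1\cap\omega_k^\perp$. By part (a) and continuity, $\partial_{\omega_k}u=0$ on $\partial B_1\cap\omega_k^\perp$ for every $k$. Since the $\omega_k$ are dense, the tangential gradient of $u$ vanishes on $\partial B_1$. So $u$ is constant there, and Lemma \ref{trace} completes the proof.
\end{proof}

\subsection{Failure of $C^1$ regularity without homogeneity}

\begin{proof}[Proof of Theorem \textup{\ref{thm4}(c)}]
Let $(a_k)_{k\ge0}$ run periodically through the positive even functions $1$ and $2+\omega_i\omega_l$, $1\le i,l\le n$, on the sphere. Define
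\[
K(dz)=a_k(z/|z|)\,|z|^{-n-2s}dz\qquad\text{for }2^{-(k+1)^2}\le|z|<2^{-k^2},
\]
and $K(dz)=|z|^{-n-2s}dz$ for $|z|\ge1$. Let $r_k=2^{-k^2-k}$. Each of the above functions $a$ is the spectral density of a limit of the measures $K_{r_k}$ along a subsequence.

Let $u\in C^1(\overline{B_1})$ be a solution. Let $p\in\partial B_1$, $\nu=\nu(p)$ and $b=\nabla u(p)$. By \eqref{ext}, Lemma \ref{flat}(b) and \eqref{mom}, we have $|u(x)-u(p)|\le C|x-p|$ in $\R^n$. Hence, after a rotation, Proposition \ref{comp} applies with $\gamma=1$ to the functions $r_k^{-1}\big(u(p+r_k\,\cdot)-u(p)\big)$.

Each limit solves the half-space problem for one of the stable operators, and it equals $b\cdot x$ in the half-space. By Theorem \ref{liou}(c),
\[
\int_{\mathbb S^{n-1}}(\omega\cdot\nu)_+^{2s-1}(b\cdot\omega)\,a(\omega)\,d\omega=0
\]
for each $a$ in the family. By linearity, this also holds for $a(\omega)=(\omega\cdot\nu)(\omega\cdot b)$, which forces $b=0$. Thus every $C^1$ solution is constant on $\partial B_1$, and Lemma \ref{trace} gives the result.
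\end{proof}

\end{document}
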